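\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
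\newcommand{\fP}{\mathfrak{P}}

\begin{document}

\title[Ordinary primes and ring class twists]{Ordinary primes and the non-vanishing of ring class twists of modular $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $2k>2$ on $\Gamma_0(N)$, and let $D$ be a large negative fundamental discriminant, prime to $N$, for which the ring class twists of $f$ have root number $+1$. We prove that there is a prime $p=O(\log|D|)$ such that $\gg|D|^{1/2-\varepsilon}$ of the twists of conductor $p$ do not vanish at the center. The exponent is best possible, and for prime discriminants we obtain a positive proportion of the family. The proof is unconditional. It rests on a congruence between periods of discriminants $D$ and $Dp^2$, and on a lower bound for the number of ordinary primes of $f$, which we derive from the Eichler integral.
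\end{abstract}

\maketitle

\section{Introduction and statement of results}

For an integer $k>1$, let $f(\tau)=\sum_{m\ge1}a(m)q^m$ ($q=e^{2\pi i\tau}$) be a normalized newform of weight $2k$ on $\Gamma_0(N)$. Let $D<-4$ be a fundamental discriminant and $c$ a positive integer, both prime to $N$. We write $\Cl(Dc^2)$ for the group of classes of primitive positive definite binary quadratic forms of discriminant $Dc^2$, and $h(Dc^2)$ for its order. A character $\chi$ of this group is a ring class character of $K:=\Q(\sqrt D)$. Define
\[
L(f,\chi,s):=L(f\times\theta_\chi,s),
\]
the Rankin--Selberg convolution of $f$ with the weight one theta series of the primitive character inducing $\chi$. Its functional equation under $s\mapsto 2k-s$ has sign $-\left(\frac DN\right)$. We call $D$ \emph{admissible} if $\left(\frac DN\right)=-1$. One then expects that $L(f,\chi,k)\neq0$ for most $\chi$.

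These central values are governed by periods attached to individual classes of quadratic forms. For positive discriminants the periods are the Petersson products of $f$ with hyperbolic Poincar\'e series $f_{k,D,\mathcal A}$. The sum $f_{k,D}$ of these series over the classes $\mathcal A$ is a coefficient of the Kohnen--Zagier kernel of the Shintani lift \cite{KZ}. Bringmann, Kane, and Kohnen \cite{BKK} built locally harmonic Maass forms out of the Eichler integrals of these series, and they showed that the Hecke operator $T_p$ links their forms of discriminants $D$ and $Dp^2$, as it does for $f_{k,D}$ \cite{Parson}. For admissible negative discriminants, the corresponding periods are values of harmonic polynomials of degree $k-1$ at lattice points on ellipsoids. In both cases the plain sum over the classes leads to the Shintani lift, while Waldspurger \cite{Wa} related the sum weighted by $\chi$ to $L(f,\chi,k)$. The basic problem is to decide how many of the weighted sums are non-zero.

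When $K$ and $p$ are fixed and the conductor $p^n$ tends to infinity, this is well understood through work of Vatsal \cite{Va}, Cornut and Vatsal \cite{CV}, and Chida and Hsieh \cite{CH}. Much less is known when $K$ varies. Michel and Venkatesh \cite{MV} combined equidistribution with subconvexity to find $\gg|D|^{\delta}$ non-vanishing class group twists, for any $\delta<\frac1{2700}$, of Maass forms of level one and of forms of weight two and prime level. Their approach was developed further by Templier \cite{Te} and Nordentoft \cite{No}. Its exponent is the saving in a subconvexity bound, so it needs the Lindel\"of hypothesis to approach the size $|D|^{1/2+o(1)}$ of the family. Using the Andr\'e--Oort conjecture, Burungale and Hida \cite{BH} and Burungale and Tian \cite{BT} proved in many further cases that the count tends to infinity. Burungale and Tian conjectured the lower bound $|D|^{1/2-\varepsilon}$ for every fixed conductor \cite[Conjecture 1.1]{BT}.

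We reach this exponent by allowing a conductor of logarithmic size. Let $h_4(D)$ be the number of elements of $\Cl(D)$ whose order divides $4$. Genus theory gives $h_4(D)\le4^{\omega(D)-1}\ll_\varepsilon|D|^{\varepsilon}$, where $\omega(D)$ counts the prime factors of $D$.

\begin{theorem}\label{thm:main}
There is a constant $C>0$, depending only on $f$, with the following property. For every admissible $D$ with $|D|>C$ there is a prime $p\le C\log|D|$, not dividing $ND$, such that for all $n\ge1$
\[
\#\left\{\chi\in\widehat{\Cl}\left(Dp^{2n}\right):L(f,\chi,k)\ne0\right\}\ \ge\ \frac{h(Dp^{2n})}{C\,h_4(D)}.
\]
In particular, $L(f,\chi,k)\neq0$ for $\gg_{f,\varepsilon}|D|^{1/2-\varepsilon}$ characters of $\Cl(Dp^2)$, and for a positive proportion of them if $-D$ is prime.
\end{theorem}

\begin{remarks}
\noindent
\begin{enumerate}
\item The family has $h(Dp^2)\ll|D|^{1/2}(\log|D|)^2$ members, so the exponent $\frac12$ cannot be improved. The constants are ineffective, because we use Duke's equidistribution theorem and Siegel's lower bound for $h(D)$.
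\item Since $p$ depends on $D$, the theorem does not settle the conjecture for a fixed conductor. The method also does not apply to weight two, to root number $-1$ (which includes all forms of level one), or to positive discriminants.
\end{enumerate}
\end{remarks}

The proof identifies the characters which are counted. For $p\nmid2D$, the kernel of $\Cl(Dp^{2n})\to\Cl(D)$ contains a unique subgroup $\mathcal C_p$ of order
\[
e_p:=p-\left(\tfrac Dp\right),
\]
and this subgroup is cyclic. We call $\chi$ \emph{faithful at $p$} if it is injective on $\mathcal C_p$. Such characters make up a proportion $\varphi(e_p)/e_p$ of the family. In the simplest situation, a single integer controls their vanishing at all conductors at once.

\begin{theorem}\label{thm:precise}
Suppose that $k>2$ and that $f$ has rational coefficients. Let $D$ be admissible, with $-D$ a sufficiently large prime. Then there is a positive integer $Z$ with
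\[
\log Z\le2(k+1)h(D)\log|D|
\]
such that the following holds for every prime $p\nmid2NDh(D)a(p)$ and every $n\ge1$. Among the characters of $\Cl(Dp^{2n})$ which are faithful at $p$, the proportion with $L(f,\chi,k)=0$ is at most $\ord_p(Z)/h(D)$.
\end{theorem}

\begin{remark}
Thus none of these values vanishes if $p\nmid Z$, and the proportion exceeds $\varepsilon$ for at most $2(k+1)\varepsilon^{-1}\log|D|$ of the primes in question. One may take, for example, $f=\eta(\tau)^6\eta(3\tau)^6$ and $-D\equiv7\pmod{12}$.
\end{remark}

The condition $p\nmid a(p)$ enters through a congruence, so we must know that it holds often. Let $F$ be the totally real number field generated by the $a(m)$. We say that $p$ is \emph{ordinary} if $a(p)$ is a unit at some prime of $F$ above $p$.

\begin{theorem}\label{thm:ordinary}
There is a constant $c_f>0$ such that, for all sufficiently large $X$,
\[
\sum_{\substack{p\le X\\ p\text{ ordinary}}}\log p\ \ge\ c_fX.
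\]
\end{theorem}

\begin{remark}
For Ramanujan's $\Delta$-function this is the main result of \cite{Ord}, with lower density greater than $\frac1{500}$. There too the problem is reduced to the denominators of the numbers $a(m)/m$. No discriminant is admissible for $\Delta$, so we include a proof for all levels and weights. It uses an auxiliary function of the kind familiar from \cite{BDGP} and \cite{CDT}.
\end{remark}

To prove the first two theorems, we replace the harmonic polynomial by one of its derivatives. This gives periods $S(\psi)$ of discriminant $D$, indexed by Hecke characters $\psi$ of infinite order. As Rohrlich observed \cite{Ro}, such characters have very large Galois orbits, so one non-zero period yields many. The $S(\psi)$ are algebraic integers of size $|D|^{O(1)}$, and hence only $O(\log|D|)$ primes can divide a sizable part of the non-zero ones. At any other ordinary prime, the Hecke relation between $D$ and $Dp^2$ carries their non-vanishing over to characters of finite order. The congruence behind this step is a form of the one underlying the anticyclotomic $p$-adic $L$-function \cite{CH}. For a fixed prime $p$, moving non-vanishing between critical values by congruences is a known device (see, e.g., \cite{DJR}).

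We introduce the periods in Section \ref{sec:periods} and study the numbers $S(\psi)$ in Section \ref{sec:galois}. The congruence is the subject of Section \ref{sec:hecke}. Section \ref{sec:eichler}, which is independent of these, contains the proof of Theorem \ref{thm:ordinary}. Theorems \ref{thm:main} and \ref{thm:precise} are deduced in Section \ref{sec:proofs}.

\section{Quaternionic modular forms and their periods}\label{sec:periods}

In this section we collect the facts that we need from the theory of automorphic forms. Throughout the paper $\Qb\subset\C$ and $d:=[F:\Q]$, and implied constants depend only on $f$ unless we say otherwise. We write $\fo$ for the ring of integers of $K$ and $h:=h(D)$. For rings and fields, a hat denotes the tensor product with $\widehat\Z$. The primes dividing $N$ can split in $K$ in only finitely many ways, so we fix one such pattern with $\left(\frac DN\right)=-1$ and consider only those $D$ which follow it.

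Let $B$ be the definite quaternion algebra over $\Q$ whose ramified primes are the inert primes $\ell$ with $\ord_\ell(N)$ odd. There is an odd number of them. Fix a maximal order $\OO\subset B$. The automorphic representation of $f$ has a Jacquet--Langlands transfer $\pi$ to $B^\times$.

For $\ell\mid N$ the algebra $K_\ell$ does not depend on $D$, and we fix an embedding $\iota_\ell:K_\ell\to B_\ell$ with $\iota_\ell(\fo_\ell)\subset\OO_\ell$. Then $\pi_\ell$ contains a non-zero vector fixed by $\iota_\ell(\fo_\ell^\times)$. For split $\ell$ one takes the new vector. For inert $\ell$ this is the theorem of Tunnell and Saito \cite{Tu,Sa}, since the local root number over $K_\ell$ is $(-1)^{\ord_\ell(N)}$ (see also \cite{Gr}). Let $U_\ell$ be the stabilizer of such a vector in $\OO_\ell^\times$, let $U_\ell:=\OO_\ell^\times$ for $\ell\nmid N$, and put $U:=\prod_\ell U_\ell$. The group $U$ contains $\widehat\Z^\times$, and the reduced norm maps it onto $\widehat\Z^\times$.

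Let $V\subset B$ be the space of elements of trace zero. The reduced norm makes $V\otimes\R$ a Euclidean space with unit sphere $\mathbb S$, and we denote the associated Hermitian norm on $V\otimes\C$ by $\|\cdot\|$. The representation $\pi_\infty$ is realized on the homogeneous harmonic polynomials of degree $k-1$ on $V$. Hence there is a non-zero function $\Phi$ on $\widehat B^\times$, whose values are such polynomials, satisfying
\begin{align}
\Phi(\gamma x\upsilon)(y)&=\Phi(x)\left(\gamma^{-1}y\gamma\right)&&\left(\gamma\in B^\times,\ \upsilon\in U\right),\label{eqn:invariance}\\
p^{k-1}\sum_\beta\Phi(x\beta)&=a(p)\Phi(x)&&(p\nmid N).\label{eqn:eigen}
\end{align}
Here $\beta$ runs over the $p+1$ cosets in $U_p\left(\begin{smallmatrix}1&0\\0&p\end{smallmatrix}\right)U_p/U_p$. These are linear conditions defined over $F$, so we may take $\Phi$ to have coefficients in $F$. By strong multiplicity one, every solution belongs to $\pi$.

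Put $V_x:=V\cap x\widehat\OO x^{-1}$. The set $B^\times\backslash\widehat B^\times/U$ is finite, so the lattices $V_x$ fall into finitely many isometry classes. For the same reason, after scaling $\Phi$ we have the following for all $x$.
\begin{enumerate}
\item[(I)] With respect to a $\Z$-basis of $V_x$, the coefficients of $\Phi(x)$ are algebraic integers.
\item[(II)] Every Galois conjugate $\Phi^\sigma$ satisfies $|\Phi^\sigma(x)(y)|\ll\|y\|^{k-1}$ on $V\otimes\C$.
\end{enumerate}

So far nothing depends on $D$. Now embed $K$ in $B$, and let $\delta\in V$ be the image of $\sqrt D$. Choose $x_D\in\widehat B^\times$ such that $x_D^{-1}\widehat\fo\,x_D\subset\widehat\OO$ and such that $\alpha\mapsto x_D^{-1}\alpha x_D$ equals $\iota_\ell$ at each $\ell\mid N$. Set
\[
\RR:=B\cap x_D\widehat\OO x_D^{-1},\qquad\Phi_D(x):=\Phi(xx_D).
\]
Then $\RR$ is a maximal order containing $\fo$. The function $\Phi_D$ is right invariant under the center, under $\widehat\fo^\times$, and under $\RR_p^\times$ for $p\nmid N$.

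We use Duke's theorem \cite{Du} in the following form.

\begin{proposition}\label{prop:duke}
Let $\Omega$ be a non-empty open subset of $(\widehat B^\times/U)\times\mathbb S$ which is stable under $B^\times$. If $|D|$ is large enough, then $\left(tx_D,\delta/\sqrt{|D|}\right)\in\Omega$ for some $t\in\widehat K^\times$.
\end{proposition}

Indeed, the adelic version of Duke's theorem (see \cite[Theorem 4.6]{ELMV}) states that every weak limit of the natural probability measures on these torus orbits is invariant under the adelic points of the norm one group of $B$. Since $U$ has reduced norm $\widehat\Z^\times$, each orbit of that group maps onto $B^\times\backslash((\widehat B^\times/U)\times\mathbb S)$.

To define the periods, let $p\nmid2ND$. We identify $\RR_p$ with $\operatorname{End}_{\Z_p}(\fo_p)$, with $\fo_p$ acting by multiplication, and we write matrices in the basis $1,\delta$. Thus
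\[
\delta=\begin{pmatrix}0&D\\1&0\end{pmatrix},\qquad\text{and we put}\qquad\beta_n:=\begin{pmatrix}1&0\\0&p^n\end{pmatrix}\in B_p^\times.
\]
The lattice $\beta_n\fo_p$ is the order $\Lambda_n:=\Z_p+p^n\fo_p$. For $n\ge0$ and $t\in\widehat K^\times$ define
\[
A_n(t):=\Phi_D(t\beta_n)\left(p^n\delta\right).
\]
Since $p^n\delta\in V_{t\beta_nx_D}$, this is an integer of $F$ by (I). It depends only on the image of $t$ in
\[
K^\times\Big\backslash\widehat K^\times\Big/\Lambda_n^\times\prod_{\ell\ne p}\fo_\ell^\times=\Cl\left(Dp^{2n}\right).
\]
For a character $\chi$ of this group we set
\[
P_n(\chi):=\sum_{t\in\Cl(Dp^{2n})}\chi(t)A_n(t).
\]
Up to a positive factor, $P_n(\chi)$ is the toric integral against $\chi$ of the automorphic form $(x,x_\infty)\mapsto\Phi_D(x\beta_n)(x_\infty\delta x_\infty^{-1})$, which lies in $\pi$. Waldspurger's theorem \cite[Th\'eor\`eme 2]{Wa} says that such an integral vanishes whenever the central value does. Therefore
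\begin{equation}\label{eqn:wald}
P_n(\chi)\ne0\quad\Longrightarrow\quad L(f,\chi,k)\ne0.
\end{equation}

\section{Hecke characters and Galois conjugation}\label{sec:galois}

In this section we construct the periods $S(\psi)$ and show that many of them are units at most primes.

Let $\Psi$ be the set of homomorphisms $\psi$ from the group of fractional ideals of $K$ to $\Qb^\times$ such that
\[
\psi(\alpha\fo)=\alpha/\overline\alpha\qquad\left(\alpha\in K^\times\right).
\]
Since $\fo^\times=\{\pm1\}$, there are exactly $h$ of them, and any two differ by a character of $\Cl(D)$. The number $\psi(\fa)$ generates the ideal $\fa/\overline\fa$ over the algebraic integers, and all of its conjugates have absolute value one. For $t\in\widehat K^\times$ we write $\psi(t)$ for the value of $\psi$ on the ideal of $t$.

Choose $y\in V_{x_D}$, not proportional to $\delta$, with $\|y\|\ll1$. Then $w:=\delta y-y\delta$ is non-zero and anticommutes with $\delta$. The vectors $w$ and $\delta w$ lie in $V_{x_D}$ and span the plane orthogonal to $\delta$. Put
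\[
u:=\delta w\otimes1+w\otimes\sqrt D\ \in\ V_{x_D}\otimes\fo.
\]
We have $\|u\|\ll|D|$ and $\delta u=-u\delta=\sqrt D\,u$. Consequently
\begin{equation}\label{eqn:eigenvector}
\alpha u\alpha^{-1}=\left(\alpha/\overline\alpha\right)u\qquad\left(\alpha\in K^\times\right),
\end{equation}
where the left side is conjugation in $B$ and the right side is scalar multiplication. Once an embedding $\Qb\to\Qb_\ell$ is chosen, \eqref{eqn:eigenvector} also holds for $\alpha\in K_\ell^\times$, with the scalar read through the induced map $K\otimes\Q_\ell\to\Qb_\ell$.

For $t\in\widehat K^\times$, let $G(t)\in KF$ be the coefficient of $T$ in the polynomial $\Phi_D(t)(\delta+Tu)$. By \eqref{eqn:invariance} and \eqref{eqn:eigenvector} we have $G(\alpha t)=(\overline\alpha/\alpha)G(t)$ for $\alpha\in K^\times$. Hence $\psi(t)G(t)$ is a function on $\Cl(D)$, and we may define
\[
S(\psi):=\sum_{t\in\Cl(D)}\psi(t)G(t),\qquad\Psi^*:=\{\psi\in\Psi:S(\psi)\ne0\}.
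\]
Note that
\begin{equation}\label{eqn:equivariance}
S(\psi)^\sigma=S(\psi^\sigma)\qquad\text{for }\sigma\in\Gal\left(\Qb/KF\right).
\end{equation}

\begin{lemma}\label{lem:size}
Let $|D|$ be sufficiently large. Then $\Psi^*$ is not empty, and each $S(\psi)$ is an algebraic integer whose conjugates have absolute value at most $|D|^{k+1}$.
\end{lemma}

\begin{proof}
A non-zero harmonic polynomial of positive degree is not constant on $\mathbb S$. We may therefore apply Proposition \ref{prop:duke} to the set of pairs $(x,y)$ such that $y$ is not a critical point of $\Phi(x)|_{\mathbb S}$. The polynomials $\Phi(x)$ are real, and the real and imaginary parts of $u$ span the plane orthogonal to $\delta$. It follows that $G(t)\neq0$ for some $t$. Fourier inversion on $\Cl(D)$ then gives $\Psi^*\ne\emptyset$.

Fix an embedding $\Qb\to\Qb_\ell$. Both $\delta$ and $t_\ell ut_\ell^{-1}=(t_\ell/\overline t_\ell)u$ lie in $V_{tx_D}\otimes\overline\Z_\ell$, so $(t_\ell/\overline t_\ell)G(t)$ is integral by (I). Since $\psi(t)$ has the same valuation as $t_\ell/\overline t_\ell$, each term of $S(\psi)$ is integral.

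Finally, (II) and Cauchy's estimate bound the conjugates of $G(t)$ by $O(\|u\|\,\|\delta\|^{k-2})=O(|D|^{k/2})$. As $h\le|D|$, the stated bound follows.
\end{proof}

The next lemma is a variant of Rohrlich's theorem \cite{Ro} which takes the field $F$ into account.

\begin{lemma}\label{lem:orbit}
Let $|D|$ be sufficiently large, let $\psi\in\Psi$, and let $\rho$ be a character of $\Cl(D)$. Then $\psi\rho^4=\psi^\sigma$ for some $\sigma\in\Gal(\Qb/KF)$.
\end{lemma}

\begin{proof}
Let $F'$ be the Galois closure of $F$, which is totally real. If $KF'$ contains a root of unity $\zeta\ne\pm1$, then $KF'=F'(\zeta)$ and $\zeta$ has bounded degree. This happens for only finitely many $K$, which we discard.

Let $E$ be obtained from $KF'$ by adjoining the $2h$-th roots of unity. The map $\sigma\mapsto\psi^\sigma/\psi$ is a homomorphism from $\Gal(\Qb/E)$ to the character group of $\Cl(D)$. Its image consists of the characters trivial on the subgroup $H:=\{[\fa]:\psi(\fa)\in E\}$. It is thus enough to show that $H$ is killed by $4$.

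Suppose that $z:=\psi(\fa)\in E$. Since $z^h\in K$, the quotient $\zeta_\sigma:=\sigma(z)/z$ is an $h$-th root of unity for each $\sigma\in\Gal(E/K)$. Let $\lambda\in\Gal(E/KF')$, and choose an integer $r$ such that $\lambda$ raises $2h$-th roots of unity to the $r$-th power. The element $\lambda$ is central in $\Gal(E/K)$, and $\sigma\lambda(z)=\lambda\sigma(z)$ reads
\[
\frac{\sigma(\zeta_\lambda)}{\zeta_\lambda}=\zeta_\sigma^{\,r-1}=\frac{\sigma(z^{r-1})}{z^{r-1}}.
\]
So $z^{r-1}/\zeta_\lambda$ lies in $K$. It generates $(\fa/\overline\fa)^{r-1}$, whence $[\fa]^{2(r-1)}=1$. As $\lambda$ varies, the greatest common divisor of $2h$ and the integers $r-1$ is the number of $2h$-th roots of unity in $KF'$, namely $2$. Therefore $[\fa]^4=1$.
\end{proof}

\begin{proposition}\label{prop:units}
For sufficiently large $|D|$ the following hold.
\begin{enumerate}
\item The set $\Psi^*$ is stable under multiplication by fourth powers of characters of $\Cl(D)$, and $\#\Psi^*\ge h/h_4(D)$.
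\item There is a positive integer $Z$ with
\[
\log Z\le2d(k+1)\,\#\Psi^*\log|D|
\]
such that, for every prime $p\nmid Dh\disc(F)$ and every embedding $\Qb\to\Qb_p$, at most $\ord_p(Z)$ of the numbers $S(\psi)$ with $\psi\in\Psi^*$ are non-units.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) This follows from \eqref{eqn:equivariance} and Lemmas \ref{lem:size} and \ref{lem:orbit}.

(2) By \eqref{eqn:equivariance} and Lemma \ref{lem:size}, the product $\Pi:=\prod_{\psi\in\Psi^*}S(\psi)$ is a non-zero integer of $KF$. Let $Z$ be the absolute value of its norm to $\Q$. Lemma \ref{lem:size} gives the bound for $\log Z$.

Represent the ideal classes by ideals prime to $p$. We then see that all $S(\psi)$ lie in an extension of $KF$ generated by $h$-th roots of elements which are units above $p$. This field is unramified over $\Q$ at $p$. So if the valuation is normalized to be $1$ at $p$, every non-unit $S(\psi)$ has valuation at least $1$. The valuation of $\Pi$ is at most $\ord_p(Z)$, and the claim follows.
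\end{proof}

\section{Hecke operators and a congruence for periods}\label{sec:hecke}

In this section we compare $S(\psi)$ with $P_n(\chi)$. Fix a prime $p\nmid2ND$ and an embedding $\Qb\to\Qb_p$, and let $\fP$ be the maximal ideal of $\overline\Z_p$. For $\psi\in\Psi$ put
\[
\widetilde\psi(t):=\psi(t)\,\overline t_p/t_p\in\overline\Z_p^\times\qquad\left(t\in\widehat K^\times\right).
\]
This character is trivial on $K^\times$ and on $\fo_\ell^\times$ for $\ell\ne p$, and it is congruent to $1$ on $\Lambda_1^\times$. Its reduction modulo $\fP$ is therefore a character of $\Cl(Dp^2)$. On $\mathcal C_p=\fo_p^\times/\Lambda_1^\times$ the reduction is $v\mapsto\overline v/v$, which is injective and independent of $\psi$.

Define
\[
E_p(\psi):=\begin{cases}a(p)&\text{if $p$ is inert in $K$},\\ a(p)-p^{k-1}\left(\psi(\fp)+\psi(\overline\fp)\right)&\text{if }p\fo=\fp\overline\fp.\end{cases}
\]

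\begin{proposition}\label{prop:congruence}
There is a constant $\kappa\in\overline\Z_p$ with the following property. If $\psi\in\Psi$, $n\ge1$, and $\chi$ is a character of $\Cl(Dp^{2n})$ with $\chi\equiv\widetilde\psi\pmod\fP$, then
\[
\kappa P_n(\chi)\equiv a(p)^{n-1}E_p(\psi)S(\psi)\pmod\fP.
\]
\end{proposition}

\begin{proof}
The value $\Phi_D(x)$ depends on $x_p$ only through the homothety class of the lattice $x_p\fo_p$. In these terms, the sum in \eqref{eqn:eigen} runs over the sublattices of index $p$.

We begin with $n=1$. The sublattices of index $p$ in $\fo_p$ are the $v\Lambda_1$ with $v\in\fo_p^\times/\Lambda_1^\times$, together with $\fp\fo_p=\varpi\fo_p$ and $\overline\fp\fo_p=\overline\varpi\fo_p$ if $p$ splits. Thus
\begin{equation}\label{eqn:neighbors}
a(p)\Phi_D(t)-p^{k-1}\big(\Phi_D(t\varpi)+\Phi_D(t\overline\varpi)\big)=p^{k-1}\sum_{v}\Phi_D(tv\beta_1),
\end{equation}
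where the terms involving $\varpi$ and $\overline\varpi$ are omitted for inert $p$. Suppose that $t_p=1$. By (I),
\[
\Phi_D(tv\beta_1)(y)=Q_{t,v}\left(\beta_1^{-1}v^{-1}yv\beta_1\right)
\]
for a homogeneous polynomial $Q_{t,v}$ of degree $k-1$ in the matrix entries, with coefficients in $\overline\Z_p$. Take $y=\delta+Tu$. Then $v^{-1}yv=\delta+T(\overline v/v)u$ by \eqref{eqn:eigenvector}. The matrix $u$ has entries in $\overline\Z_p$, and we call its lower left entry $u_{21}$. Since
\[
p\,\beta_1^{-1}\begin{pmatrix}y_{11}&y_{12}\\y_{21}&y_{22}\end{pmatrix}\beta_1=\begin{pmatrix}py_{11}&p^2y_{12}\\y_{21}&py_{22}\end{pmatrix},
\]
we obtain the following congruence in $\overline\Z_p[T]$:
\[
p^{k-1}\Phi_D(tv\beta_1)(\delta+Tu)\equiv\left(1+T\,\frac{\overline v}{v}\,u_{21}\right)^{k-1}Q_{t,v}\begin{pmatrix}0&0\\1&0\end{pmatrix}\pmod\fP.
\]
The constant term on the left is $A_1(tv)$. The coefficient of $T$ is therefore congruent to $\kappa(\overline v/v)A_1(tv)$, where $\kappa:=(k-1)u_{21}$. Evaluating \eqref{eqn:neighbors} at $\delta+Tu$ and taking the coefficient of $T$ gives
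\[
a(p)G(t)-p^{k-1}\big(G(t\varpi)+G(t\overline\varpi)\big)\equiv\kappa\sum_v\frac{\overline v}{v}A_1(tv)\pmod\fP.
\]
Multiply by the unit $\psi(t)$ and sum over representatives $t$ of $\Cl(D)$ with $t_p=1$. Because $\psi(\fp)\psi(\overline\fp)=1$, the left side becomes $E_p(\psi)S(\psi)$. The products $tv$ run exactly once through $\Cl(Dp^2)$, so
\begin{equation}\label{eqn:first}
E_p(\psi)S(\psi)\equiv\kappa\sum_{t\in\Cl(Dp^2)}\widetilde\psi(t)A_1(t)\pmod\fP.
\end{equation}

For $n\ge1$, the sublattices of index $p$ in $\Lambda_n$ are $p\Lambda_{n-1}$ and the $v\Lambda_{n+1}$ with $v\in\Lambda_n^\times/\Lambda_{n+1}^\times$. These $v$ form the kernel of $\Cl(Dp^{2n+2})\to\Cl(Dp^{2n})$. Hence \eqref{eqn:eigen} yields
\[
\sum_vA_{n+1}(tv)=a(p)A_n(t)-p^{2k-2}A_{n-1}(t)\equiv a(p)A_n(t)\pmod\fP.
\]
The reduction of $\chi$ factors through $\Cl(Dp^2)$. By induction, $P_n(\chi)$ is congruent to $a(p)^{n-1}$ times the sum in \eqref{eqn:first}, and the proposition follows.
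\end{proof}

\section{Eichler integrals and ordinary primes}\label{sec:eichler}

In this section we prove Theorem \ref{thm:ordinary}. Let $\DD:=\frac1{2\pi i}\frac d{d\tau}$, and let $\mathcal E_f:=\sum_{m\ge1}a(m)m^{1-2k}q^m$ be the holomorphic Eichler integral of $f$. We work with
\[
g:=\DD^{2k-2}\mathcal E_f=\sum_{m\ge1}\frac{a(m)}mq^m,\qquad g_i(\tau):=g\left(2^i\tau\right)\quad(0\le i\le4).
\]
The five functions $f_i:=\DD g_i$ are linearly independent cusp forms of weight $2k$ on $\Gamma:=\Gamma_0(M)$, where $M:=16N$.

Let $\mathcal P$ be the set of primes which are ordinary or divide $N\disc(F)$, and put
\[
Y(X):=\prod_{p\in\mathcal P}p^{\lfloor\log X/\log p\rfloor}.
\]
If $p\notin\mathcal P$, then $a(p)/p$ is an algebraic integer. The recursion $a(p^{r+1})=a(p)a(p^r)-p^{2k-1}a(p^{r-1})$ shows that $a(p^r)/p^r$ is one as well. By multiplicativity,
\begin{equation}\label{eqn:denominator}
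Y(X)\,\frac{a(m)}m\ \text{ is an algebraic integer for all }m\le X.
\end{equation}
The sum in Theorem \ref{thm:ordinary} equals $\log Y(X)+O(\sqrt X)$, so our task is to show that $\log Y(X)\gg X$.

We need two properties of the functions $g_i$. The first comes from their behavior at the cusp $0$.

\begin{lemma}\label{lem:cusp}
For $w$ in the upper half-plane, $g_i\left(-1/(w+\nu M)\right)$ is a polynomial in $\nu\in\Z$ of degree at most $2k-2$.
\end{lemma}

\begin{proof}
The function $w^{-2k}f_i(-1/w)$ is a power series in $e^{2\pi iw/M}$ without constant term, and the derivative of $g_i(-1/w)$ is $2\pi iw^{2k-2}$ times this series. Integrating termwise, we see that $g_i(-1/w)$ is a polynomial in $w$ of degree at most $2k-2$ whose coefficients have period $M$.
\end{proof}

The second is a zero estimate. Let $E_4$ be the normalized Eisenstein series of weight $4$, so that $j=E_4^3/\Delta$. For integers $J\geq 2$ and $n\ge1$ we consider the functions
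\begin{equation}\label{eqn:auxiliary}
R=\sum_{r=0}^n\ \sum_{0\le l_0,\dots,l_4<J}c_{r,l}\,E_4^{3(n-r)}\Delta^r\,g_0^{l_0}\cdots g_4^{l_4}.
\end{equation}

\begin{lemma}\label{lem:zero}
For each $J$ there is a constant $C_J\ge J^5$, independent of $n$, such that if the $c_{r,l}\in\C$ are not all zero, then $R$ vanishes at $q=0$ to order at most $C_Jn$.
\end{lemma}

We defer the proof of Lemma \ref{lem:zero} until after the main argument.

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
Let $J$ be a large integer, to be fixed in terms of $f$. The implied constants below do not depend on $J$. Let $X$ be large in terms of $J$, and put $n:=\lfloor X/C_J\rfloor$. It suffices to derive a contradiction from the assumption
\begin{equation}\label{eqn:assumption}
Y(X)^{5J}\le e^n.
\end{equation}

We first construct an auxiliary function. Write $\tau=x+iy$. For $0<y\le1$ we have $E_4^3,\Delta\ll y^{-12}$ and $g_i\ll y^{-k}$. Since $n\ge5kJ$, each product in \eqref{eqn:auxiliary} is bounded by $(2/y)^{O(n)}$. The same holds with $f$ replaced by any Galois conjugate. Cauchy's estimate at $y=J^{-5}$ then bounds the first $nJ^5$ Fourier coefficients of these products, and their conjugates, by $J^{O(n)}$. By \eqref{eqn:denominator}, all coefficients of index at most $X$ become integral after multiplication by $Y(X)^{5J}\leq e^n$.

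We ask that the first $\lfloor nJ^5/(2d)\rfloor$ coefficients of $R$ vanish. In terms of an integral basis of $F$, this is a system of at most $nJ^5/2$ linear equations in $(n+1)J^5$ unknowns, with integer coefficients of size $J^{O(n)}$. Siegel's lemma provides a non-zero solution with $c_{r,l}\in\Z$ and $|c_{r,l}|\le J^{O(n)}$. By Lemma \ref{lem:zero},
\[
R=\alpha q^\mu+O\left(q^{\mu+1}\right),\qquad\text{where }\alpha\in F^\times\text{ and }\ \frac{nJ^5}{4d}\le\mu\le X.
\]
For $0<\eta\le1$, the maximum principle applied to $R/q^\mu$ gives
\begin{equation}\label{eqn:schwarz}
|R(\tau)|\le(J/\eta)^{O(n)}e^{-2\pi\mu(y-\eta)}\qquad(y\ge\eta).
\end{equation}

We next show that $R$ is also small on part of the line $y=\eta$. Set
\[
s:=10kJ,\qquad b:=\frac1{8s^2M^2},\qquad\eta:=\frac{b^2}{64}\asymp J^{-4},\qquad\widetilde R(w):=w^{-12n}R\left(-\frac1w\right).
\]
By Lemma \ref{lem:cusp} and the modularity of $E_4$ and $\Delta$, the function $\nu\mapsto\widetilde R(w+\nu M)$ is a polynomial on $\Z$ of degree less than $s$. Let $\tau=x+i\eta$ with $\frac12\sqrt\eta\le x\le\sqrt\eta$, and let $w:=-1/\tau$. Then $\frac12\le\im(w)\le4$ and $|w|\le2/\sqrt\eta$. Choose $s$ consecutive points $w_1,\dots,w_s$ of $w+M\Z$ with $0\le\re(w_\nu)\le sM$. They satisfy $\frac12\le|w_\nu|\le2sM$, and so $\im(-1/w_\nu)\ge b$.

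By Lagrange interpolation, $|\widetilde R(w)|$ is at most $\max_\nu|\widetilde R(w_\nu)|$ times a constant depending only on $J$ and $f$. This constant is at most $e^n$ for large $X$. Applying \eqref{eqn:schwarz} at the points $-1/w_\nu$, and using $\eta\le b/2$, we find
\begin{equation}\label{eqn:gain}
|R(x+i\eta)|\le e^n\left(\frac4{\sqrt\eta}\right)^{12n}\max_\nu\left|R\left(-\frac1{w_\nu}\right)\right|\le J^{O(n)}e^{-\pi\mu b}.
\end{equation}

The bound \eqref{eqn:gain} holds for $x$ in an interval of length $b/16$. For all other $x$ we have $|R(x+i\eta)|\le J^{O(n)}$ by \eqref{eqn:schwarz}. Jensen's inequality now yields
\[
\log|\alpha|\le2\pi\mu\eta+\int_0^1\log|R(x+i\eta)|\,dx\le O(n\log J)+\frac{\pi\mu b^2}{32}-\frac{\pi\mu b^2}{16}.
\]
Since $\mu b^2\gg nJ$, we can fix $J$ so large that the right side is less than $-n$. The $c_{r,l}$ are rational, so replacing $f$ by $f^\sigma$ replaces $\alpha$ by $\alpha^\sigma$ and leaves $\mu$ unchanged. The same estimate thus holds for every conjugate of $\alpha$. By \eqref{eqn:assumption}, all conjugates of the non-zero algebraic integer $Y(X)^{5J}\alpha$ have absolute value less than one, which is impossible.
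\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
We first show that $g_0,\dots,g_4$ are algebraically independent over $\C(j)$. Let $W$ be the irreducible representation of $\SL_2(\C)$ on polynomials in $T$ of degree at most $2k-2$. The period polynomials
\[
r_i(\gamma):=\int_{\gamma^{-1}\infty}^{\infty}f_i(z)(z-T)^{2k-2}\,dz
\]
are cocycles, so $\gamma\mapsto(\gamma,r_0(\gamma),\dots,r_4(\gamma))$ is a homomorphism from $\Gamma$ to $\SL_2(\C)\ltimes W^5$. The Zariski closure $\mathcal G$ of its image maps onto $\SL_2(\C)$, and $\mathcal G\cap W^5$ is a subrepresentation of $W^5$.

If this subrepresentation were proper, it would be killed by a non-zero map $(w_i)\mapsto\sum\lambda_iw_i$. The image of $\mathcal G$ in $\SL_2(\C)\ltimes W$ would then be a Levi subgroup, hence conjugate to $\SL_2(\C)$. The cocycle of the non-zero cusp form $\sum\lambda_if_i$ would be a coboundary, contradicting the Eichler--Shimura theorem. So $\mathcal G$ is the whole group. Taking coefficients of $T^{2k-2}$, we conclude that the vectors
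\[
\left(\int_x^{\infty}f_i(z)\,dz\right)_{0\le i\le4}\qquad(x\in\Q)
\]
are Zariski dense in $\C^5$. As $\tau$ tends vertically to $x\in\Q$, the vector $(g_i(\tau))$ tends to a fixed non-zero multiple of this vector, while $|j(\tau)|\to\infty$. In any polynomial relation among $j,g_0,\dots,g_4$, the coefficient of the highest power of $j$ would thus vanish on a Zariski dense set. Hence no such relation exists.

Now put $\xi:=1/j=q+O(q^2)$, and regard $q$-series as power series in $\xi$. The derivative $dg_i/d\xi=f_i/\DD\xi$ is a meromorphic modular form of weight $2k-2$ on $\Gamma$. It is therefore an algebraic function of $\xi$ times the $(2k-2)$-th power of
\[
E_4^{1/4}={}_2F_1\left(\tfrac1{12},\tfrac5{12};1;1728\xi\right).
\]
It follows that each $g_i$, and hence each monomial in the $g_i$, satisfies a linear differential equation over $\C(\xi)$. The $J^5$ monomials in \eqref{eqn:auxiliary} are linearly independent over $\C(\xi)$. By adjoining suitable derivatives, we extend them to linearly independent power series $y_1,\dots,y_m$ which solve a first order linear differential system over $\C(\xi)$.

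Shidlovsky's lemma (see \cite[Th\'eor\`eme 1]{BB}) states that a non-zero combination of $y_1,\dots,y_m$, with polynomial coefficients of degree at most $n$, vanishes at $\xi=0$ to order at most $mn+c_0$, where $c_0$ is independent of $n$ and of the combination. Since $R/E_4^{3n}$ is such a combination, the lemma follows.
\end{proof}

\section{Non-vanishing of the central values}\label{sec:proofs}

In this section we combine the preceding results. We assume that $|D|$ is large enough for Proposition \ref{prop:units}, and we let $Z$ be the integer defined there.

\begin{proposition}\label{prop:count}
Let $p\nmid2NDh\disc(F)$ be ordinary, and let $n\ge1$. If $k>2$, then the number of characters $\chi$ of $\Cl(Dp^{2n})$ which are faithful at $p$ and satisfy $L(f,\chi,k)\ne0$ is at least
\[
\frac{\varphi(e_p)\,p^{n-1}}{d}\,\big(\#\Psi^*-\ord_p(Z)\big).
\]
If $k=2$ and $4p^4<|D|$, the same holds with $\#\Psi^*$ replaced by $\frac12\#\Psi^*$.
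\end{proposition}

\begin{proof}
Choose the embedding $\Qb\to\Qb_p$ so that $a(p)$ is a unit. Call $\psi\in\Psi^*$ \emph{good} if $S(\psi)$ and $E_p(\psi)$ are both units. By Proposition \ref{prop:units}~(2), the first condition fails at most $\ord_p(Z)$ times.

The second condition always holds for inert $p$. If $p$ splits and $\fp$ lies below $\fP$, then $\psi(\fp)$ and $\psi(\overline\fp)$ have valuations $1$ and $-1$. For $k>2$ this gives $E_p(\psi)\equiv a(p)\pmod\fP$, which is again a unit. For $k=2$ it gives $E_p(\psi)\equiv a(p)-p\psi(\overline\fp)\pmod\fP$. Every element of $\fo\setminus\Z$ has norm at least $|D|/4$, so the assumption $4p^4<|D|$ shows that $\overline\fp^{\,4}$ is not principal. Choose a character $\rho$ of $\Cl(D)$ with $\rho(\overline\fp)^4\ne1$. Since $p\nmid h$, this root of unity is not congruent to $1$. Hence $E_p(\psi)$ and $E_p(\psi\rho^4)$ cannot both be non-units. By Proposition \ref{prop:units}~(1), the second condition fails for at most half of $\Psi^*$.

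The group $\Cl(Dp^{2n})$ has order $p^{n-1}e_ph$, and $p\nmid e_ph$. So each $\widetilde\psi$ is congruent to exactly $p^{n-1}$ of its characters, and different $\psi$ give disjoint sets of characters. If $\psi$ is good, these characters satisfy $P_n(\chi)\ne0$ by Proposition \ref{prop:congruence}. They all have the same restriction $\chi_0$ to $\mathcal C_p$, and $\chi_0$ is injective.

Finally, $P_n(\chi)^\sigma=P_n(\chi^\sigma)$ for $\sigma\in\Gal(\Qb/F)$. The character $\chi_0$ has order $e_p$, so it has at least $\varphi(e_p)/d$ conjugates over $F$. Each conjugate is the restriction of equally many $\chi$ with $P_n(\chi)\neq0$. We conclude by \eqref{eqn:wald}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
Here $d=1$ and $h$ is odd, so $\Psi^*=\Psi$ by Proposition \ref{prop:units}~(1). The group $\Cl(Dp^{2n})$ has exactly $\varphi(e_p)p^{n-1}h$ characters which are faithful at $p$. The theorem now follows from Propositions \ref{prop:units}~(2) and \ref{prop:count}.
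\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X:=C_1\log|D|$, where $C_1$ is a large constant. By the \emph{weight} of a set of primes we mean the sum of $\log p$ over its members $p\le X$. By Theorem \ref{thm:ordinary}, the ordinary primes have weight at least $c_fX$. We remove three subsets.

First, the primes dividing $2NDh\disc(F)$ have weight $O(\log|D|)$. Second, the primes with $\ord_p(Z)>\frac14\#\Psi^*$ have weight at most $8d(k+1)\log|D|$, by Proposition \ref{prop:units}~(2). Third, we remove the primes with $\varphi(e_p)<c_1e_p$. To bound their weight, write $\frac{m}{\varphi(m)}=\sum_{r\mid m}\frac{\mu(r)^2}{\varphi(r)}$, where $\mu$ is the M\"obius function. The Brun--Titchmarsh inequality for $r\le\sqrt X$ and the trivial bound for larger $r$ give
\[
\sum_{p\le X}\frac{p\pm1}{\varphi(p\pm1)}\ll\frac X{\log X}.
\]
The third set thus has weight $O(c_1X)$.

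We choose $c_1$ small and then $C_1$ large, both in terms of $f$. For large $|D|$ the three sets have total weight less than $c_fX$, so some ordinary prime $p\le X$ remains. It also satisfies $4p^4<|D|$. For every $n\ge1$, Propositions \ref{prop:count} and \ref{prop:units}~(1) show that the number of $\chi$ with $L(f,\chi,k)\ne0$ is at least
\[
\frac{c_1e_pp^{n-1}}d\cdot\frac{\#\Psi^*}4\ \ge\ \frac{c_1}{4d}\cdot\frac{h(Dp^{2n})}{h_4(D)}.
\]
This is the first assertion. The others follow from Siegel's bound $h\gg_\varepsilon|D|^{1/2-\varepsilon}$ and the inequality $h_4(D)\le4^{\omega(D)-1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain, and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.
\bibitem{BB} D. Bertrand and F. Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 181--192.
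\bibitem{BKK} K. Bringmann, B. Kane, and W. Kohnen, \emph{Locally harmonic Maass forms and the kernel of the Shintani lift}, Int. Math. Res. Not. (2015), 3185--3224.
\bibitem{BH} A. Burungale and H. Hida, \emph{Andr\'e--Oort conjecture and nonvanishing of central $L$-values over Hilbert class fields}, Forum Math. Sigma \textbf{4} (2016).
\bibitem{BT} A. Burungale and Y. Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. \textbf{362} (2020), arXiv:1712.01465.
\bibitem{CDT} F. Calegari, V. Dimitrov, and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025), 627--702.
\bibitem{CH} M. Chida and M.-L. Hsieh, \emph{Special values of anticyclotomic $L$-functions for modular forms}, J. Reine Angew. Math. \textbf{741} (2018), 87--131.
\bibitem{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. \textbf{320} (2007), 121--186.
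\bibitem{DJR} M. Dimitrov, F. Januszewski, and A. Raghuram, \emph{$L$-functions of $\mathrm{GL}_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. \textbf{156} (2020), 2437--2468.
\bibitem{Du} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. \textbf{92} (1988), 73--90.
\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel, and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. \textbf{173} (2011), 815--885.
\bibitem{Gr} B. Gross, \emph{Local orders, root numbers, and modular curves}, Amer. J. Math. \textbf{110} (1988), 1153--1182.
\bibitem{KZ} W. Kohnen and D. Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. \textbf{64} (1981), 175--198.
\bibitem{MV} Ph. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. \textbf{7} (2007), 169--183.
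\bibitem{No} A. Nordentoft, \emph{Wide moments of $L$-functions I: Twists by class group characters of imaginary quadratic fields}, arXiv:2105.09130.
\bibitem{Parson} L. A. Parson, \emph{Modular integrals and indefinite binary quadratic forms}, Contemp. Math. \textbf{143} (1993), 513--523.
\bibitem{Ro} D. Rohrlich, \emph{Galois conjugacy of unramified twists of Hecke characters}, Duke Math. J. \textbf{47} (1980), 695--703.
\bibitem{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\mathrm{GL}(2)$}, Compos. Math. \textbf{85} (1993), 99--108.
\bibitem{Te} N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. \textbf{157} (2011), 109--165.
\bibitem{Tu} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$}, Amer. J. Math. \textbf{105} (1983), 1277--1307.
\bibitem{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. \textbf{148} (2002), 1--46.
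\bibitem{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. \textbf{54} (1985), 173--242.
\bibitem{Ord} \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, preprint (2026), arXiv:2612.16169.
\end{thebibliography}

\end{document}
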